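\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\p{\partial}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\E{\mathcal{E}}
\def\H{\mathcal{H}}
\def\U{\mathcal{U}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Global solutions with overturned initial surfaces]{Global solutions with
overturned initial surfaces for the 2D gravity water waves system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth finite energy solutions of the 2D gravity water waves
system in infinite depth which exist for all positive times although their
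initial surface is overturned. The tangent to the initial surface may make any
prescribed number of full turns. The surface never touches itself, it flattens
at the rate $t^{-1/2}$, and the solution has modified scattering. The data can
be taken arbitrarily small in the scale invariant norm that corresponds to a
height in $\dot H^{3/2}$. In all earlier global existence theorems for
decaying data, the surface is a graph of small slope at all times.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The gravity water waves system}
An ideal fluid of unit density fills an infinitely deep region
$\Omega(t)\subset\C$ bounded by a free surface. Its velocity and pressure solve
\begin{equation}\label{euler}
\p_t\mathbf v+\mathbf v\cdot\nabla\mathbf v=-\nabla\mathbf p-(0,1),\qquad
\nabla\cdot\mathbf v=\nabla\times\mathbf v=0 .
\end{equation}
The surface moves with the fluid, and the pressure vanishes on it.

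Our surfaces are not graphs, so we use the conformal form of \eqref{euler}, as
written in \cite{HIT}. A function on $\R$ is called holomorphic if its Fourier
transform is supported in $(-\infty,0]$, and $P$ is the projection onto such
functions. Let $Z=\alpha+W$ map the lower half plane conformally onto
$\Omega(t)$, let $Q$ be the complex velocity potential, and put
$Y=1/Z_\alpha$, $R=YQ_\alpha$. The velocity is $\bar R$, and $u=(W,Q)$ solves
\begin{equation}\label{ww}
\begin{cases}
W_t+FZ_\alpha=0,\\
Q_t+FQ_\alpha-iW+P|R|^2=0,
\end{cases}
\qquad F=P\big[|Y|^2(Q_\alpha-\bar Q_\alpha)\big].
\end{equation}
We abbreviate this to $u_t=\mathcal F(u)$. A \emph{state} is a holomorphic pair
with $W,Q_\alpha\in H^\infty$ and $Q\in\dot H^{1/2}$, such that $Z_\alpha$ has
no zero in the closed half plane. A \emph{solution} is a smooth path of states
satisfying \eqref{ww}. Its energy is finite and conserved, and is comparable to
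$\|W\|_{L^2}^2+\|Q\|_{\dot H^{1/2}}^2$ when $\|W_\alpha\|_{L^\infty}$ is small.
We use the branch of $\log Z_\alpha$ that vanishes at infinity. Its imaginary
part is the inclination of the surface. The system is invariant under
\begin{equation}\label{scaling}
(W,Q)\mapsto\big(\lambda^{-2}W(\lambda t,\lambda^2\alpha),\,
\lambda^{-3}Q(\lambda t,\lambda^2\alpha)\big).
\end{equation}

\subsection{Previous results}
Local well-posedness for large data, overturned or not, is due to Wu
\cite{Wu97}; see also \cite{HIT}. Castro, C\'ordoba, Fefferman, Gancedo and
L\'opez-Fern\'andez \cite{turn} showed that a graph can overturn. Castro,
C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{splash} showed that an
overturned surface can touch itself in finite time.

For small localized data, Wu \cite{Wu09} proved almost global existence. Global
existence and modified scattering were proved by Ionescu--Pusateri \cite{IP}
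and Alazard--Delort \cite{AD}, and then by Ifrim--Tataru \cite{IT}. Wang
\cite{Wang} found that the energy need not be finite: at low frequencies it is
enough to control the height in $\dot H^{p}$ with $p=1/5$. Ai--Ifrim--Tataru
\cite{AIT1,AIT2} reached $p=1/4$ and lowered the regularity. Su--Su--Wang
\cite{SSW} obtained global solutions with two point vortices. In three
dimensions, Ifrim--Pineau--Tataru \cite{IPT} recently proved global existence
for data that are small in the critical Besov space.

\subsection{The slope condition}
The work of Wang shows that the energy is not the quantity that has to be
small. Scaling points instead to $p=3/2$, that is, to
\[
\mathcal N(u)=\|\log Z_\alpha(0)\|_{\dot H^{1/2}}^2+\|R_\alpha(0)\|_{L^2}^2 .
\]
This quantity does not control the slope. By contrast, the hypotheses of all
the global results above force the slope to be small.

Wu \cite{Wu20} asked whether the smallness of the steepness can be removed from
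the long time theory. She proved lifespans of order $\epsilon^{-5/2}$ and
$\epsilon^{-3}$ for arbitrarily steep waves that are small in norms of this
kind. That is the closest earlier result. As far as we know, it has been open
whether any overturned wave of finite energy stays regular forever. We show
that this happens, with an arbitrary amount of overturning.

\subsection{The main result}
For $t,\alpha>0$ let
\[
v=\frac\alpha t,\qquad \omega=\frac1{2v},\qquad \phi=\frac{t^2}{4\alpha},
\qquad\text{so that}\quad \phi_t=\omega,\quad\phi_\alpha=-\omega^2 .
\]
For an amplitude $g(t,v)$ with compact support in $v>0$, define the modulated
Stokes wave
\begin{equation}\label{U}
U[g]=i\big(Ae^{i\phi}+\omega^2A^2e^{2i\phi}\big)\,(1,\omega^{-1}),\qquad
A=t^{-1/2}\omega^{-5/2}g .
\end{equation}
For $\gamma\in C_c^\infty((0,\infty))$ let
$U_\gamma=U[\gamma e^{\frac i2|\gamma|^2\log t}]$. We use the norms
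\begin{gather*}
\|\gamma\|_*^2=\int_0^\infty\sup_{v/2\le v'\le2v}|\gamma(v')|^2\,\frac{dv}v,\\
\|u\|_{X^k}=\|W\|_{\dot H^{1/4}}+\|Q\|_{\dot H^{3/4}}
+\|(W_\alpha,Q_\alpha)\|_{H^k}.
\end{gather*}
The notation $O(t^{m+})$ means $O(t^{m+\delta})$ for every $\delta>0$. A
solution is \emph{outgoing with profile $\gamma$} if, for every $k$,
\[
\|u(t)-U_\gamma(t)\|_{X^k}=O(t^{-3/4+})\quad\text{as }t\to+\infty .
\]

\begin{theorem}\label{main}
Let $\zeta\in\C$ and $\delta>0$. There is a smooth finite energy solution of
\eqref{ww} on $[0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] $|\log Z_\alpha(0,\alpha_*)-\zeta|\le\delta$ at some point
$\alpha_*$.
\item[(ii)] For every $t\ge0$ the map $Z(t)$ is injective on the closed half
plane. Thus the surface is embedded, and we have a solution of \eqref{euler}.
\item[(iii)] The solution is outgoing with a profile $\gamma$. In particular
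$\|(W_\alpha,R)(t)\|_{W^{k,\infty}}\le C_k(1+t)^{-1/2}$ for every $k$.
\item[(iv)] $\mathcal N(u)+\|\gamma\|_*^2\le\delta$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $\Im\zeta>\pi+\delta$, the initial surface is not a graph over any line. If
$\Im\zeta>2\pi n+\delta$, its tangent makes $n$ full turns. The Taylor
coefficient at $\alpha_*$ is $(1+O(\delta))e^{-\Re\zeta}$, so it can be
arbitrarily small or large. By \eqref{scaling}, the energy can have any
positive value.
\end{remark}

\begin{remark}
The theorem constructs particular solutions, forward in time. We do not prove
that all localized data with small $\mathcal N$ give global solutions, and we
say nothing about negative times.
\end{remark}

\subsection{Main difficulties and main ideas of the proof}
We place a very small copy of an outgoing solution on the flank of a long wave
of steepness $\epsilon$. This tilts the copy by an angle of order $\epsilon$,
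and it increases $\mathcal N$ by only about $\epsilon^2$. After
$O(1/\epsilon)$ repetitions the tilt is as large as we please, and $\mathcal N$
is still small. The whole problem is to show that the combined wave is again
global and outgoing.

\subsubsection{The short wave is not a perturbation of a free wave}
The long wave stretches the surface and changes the effective gravity. The
resulting change in the phase of the short wave is unbounded as the scales
separate, so the usual vector field norms are not controlled uniformly. We
therefore construct the solution backward from $t=\infty$. In variables
attached to one particle of the long wave, the short wave solves the flat
system up to terms with integrable coefficients. This allows a WKB
construction that is uniform in the ratio of the scales and valid up to
$t=\infty$.

\subsubsection{Loss of derivatives}
The cubic estimates of \cite{AIT1} control differences of solutions only in a
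weak norm. The bounds they give for high norms degenerate as the final time
tends to infinity. We compare the exact solutions that pass through successive
points of the approximate one, and we interpolate on each dyadic block of times
separately. The resulting series converges.

\subsubsection{Large slope}
The estimates of \cite{AIT1} need a small slope. For this reason each new wave
is added at the \emph{largest} scale. The slope is then large only for a time
which is bounded in the units of the short wave, and on that interval an
ordinary energy estimate suffices.

Several ingredients are borrowed. Solving backward from an asymptotic profile
goes back to Ozawa \cite{Oz}; see Yu \cite{Yu} for quasilinear equations. The
use of very accurate approximate solutions to offset a weak stability estimate
is familiar from Grenier \cite{Gr}. The linearized estimate is applied along a
family of solutions as in \cite{AIT2}, and the telescoping is the classical one
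from the error analysis of numerical schemes. The modulation of short waves by
long ones was computed formally by Longuet-Higgins--Stewart \cite{LHS}. Summing
many scales to exploit $\dot H^{1/2}\not\subset L^\infty$ is standard in
ill-posedness theory, see for instance \cite{BL}.

\subsection{Outline}
Section \ref{prelim} recalls the known estimates and reduces Theorem
\ref{main} to two propositions. Section \ref{energy} contains the stability
estimate. The two propositions are proved in Sections \ref{wkb} and
\ref{glue}. Appendix \ref{app} treats the time interval on which the slope is
large.

\section{Preliminaries}\label{prelim}

\subsection{Notations and known estimates}
Let $D_t=\p_t+b\p_\alpha$. Solutions satisfy $D_tZ=\bar R$ and (see \cite{HIT})
\begin{gather}
D_tY=|Y|^2R_\alpha-MY,\qquad D_tR=i-iaY,\label{diff}\\
b=2\Re P(R\bar Y),\quad M=2\Re P(Y\bar R_\alpha-R\bar Y_\alpha),\quad
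a=1+2\Im P(R\bar R_\alpha).\notag
\end{gather}
The Taylor coefficient is $a|Y|$, and
\begin{equation}\label{a}
a(\alpha)=1+\frac1{2\pi}\int\frac{|R(\alpha)-R(\alpha')|^2}
{(\alpha-\alpha')^2}\,d\alpha' .
\end{equation}
By Hardy's inequality, $1\le a\le1+C\|R_\alpha\|_{L^2}^2$. For a state we put
\begin{align*}
\A&=\|(W_\alpha,Y-1)\|_{L^\infty}
+\||D|^{\frac12}R\|_{L^\infty\cap\dot B^0_{\infty,2}}
+\|(|D|^{\frac14}W_\alpha,|D|^{\frac34}R)\|_{L^4},\\
\B&=\|W_\alpha\|_{\dot B^{1/4}_{\infty,2}}+\|R\|_{\dot B^{3/4}_{\infty,2}},
\qquad \H_N=\|W_\alpha\|_{\dot H^N}+\|R\|_{\dot H^{N+1/2}} .
\end{align*}
Under \eqref{scaling}, $\A$ is invariant and $\B^2$ scales like $1/t$. While
$\A$ is small, $\A$ and $\B$ are Lipschitz functions of $(W_\alpha,R)\in H^4$.
A tangent vector $(w,q)$ at a state is measured by
\[
|(w,q)|_u=\|w\|_{\dot H^{1/4}}+\|q-Rw\|_{\dot H^{3/4}} .
\]

We use two results from the literature.

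\begin{theorem}[{\cite[Theorem 1]{HIT}}]\label{lwp}
Every state launches a unique solution, forward and backward in time. It can be
continued as long as $\|Y\|_{L^\infty}+\|(W_\alpha,R)\|_{H^3}$ stays bounded.
\end{theorem}

As usual, a smooth path of data gives a smooth family of solutions, whose
derivative solves the linearized equation.

\begin{theorem}[\cite{AIT1}; restated in {\cite[Section 3]{AIT2}}]\label{ait}
For each $N$ there are $\eta_N,C_N>0$ such that the following holds. Let $u$ be
a solution with $\A\le\eta_N$ between the times $t$ and $t'$, and let $(w,q)$
solve the equation linearized at $u$. With
$I=C_N\exp\big(C_N\big|\int_t^{t'}\B^2\big|\big)$ we have
\[
\H_N(u(t))\le I\,\H_N(u(t')),\qquad
|(w,q)(t)|_{u(t)}\le I\,|(w,q)(t')|_{u(t')} .
\]
\end{theorem}

This is the integrated form of the balanced cubic estimates of \cite{AIT1}.
Both time directions are covered, because \eqref{ww} is reversible.

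\subsection{The real form of the equations}
For a path of states define $\E=(\E_1,\E_2)$ by
\begin{equation}\label{E}
\E_1=\Im(Z_t\bar Z_\alpha+Q_\alpha),\qquad
\E_2=\Re(Q_t-RZ_t)+\tfrac12|R|^2+\Im W .
\end{equation}
These are the kinematic and Bernoulli conditions, and they are local. Let
$(\mathsf w,\mathsf q)=u_t-\mathcal F(u)$. The functions $Y\mathsf w$ and
$\mathsf q-R\mathsf w$ are holomorphic, the first has imaginary part
$|Y|^2\E_1$, and the second has real part $\E_2$. Hence
\begin{equation}\label{defect}
\mathsf w=2iZ_\alpha P(|Y|^2\E_1),\qquad \mathsf q-R\mathsf w=2P\E_2 .
\end{equation}
The fractional Leibniz rule and $\dot H^{1/4}\subset L^4$ give
\begin{equation}\label{mult}
\|ff'\|_{\dot H^{1/4}}\lesssim
\big(\|f\|_{L^\infty}+\||D|^{1/4}f\|_{L^4}\big)\|f'\|_{\dot H^{1/4}} .
\end{equation}
So when $\A$ is small,
\begin{equation}\label{defect2}
|u_t-\mathcal F(u)|_u\lesssim\|\E_1\|_{\dot H^{1/4}}+\|\E_2\|_{\dot H^{3/4}} .
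\end{equation}

\subsection{Symbols}
Fix a cone $\{\alpha/t\in J\}$, where $J\subset(0,\infty)$ is a compact
interval, and write $\p=(\p_t,\p_\alpha)$. The class $S^m$ consists of the
smooth functions with
\[
\|\p^\kappa f(t)\|_{L^2}=O(t^{1/2-m-|\kappa|+})\quad\text{for all }\kappa .
\]
Then $\p^\kappa f=O(t^{-m-|\kappa|+})$ pointwise,
$S^mS^{m'}\subset S^{m+m'}$ and $PS^m\subset S^m$. Let $S^m_c$ be the subclass
supported in the cone. Let $O^m$ be the class of finite sums
$\sum f_ne^{in\phi}$ with $f_0\in S^m$ and $f_n\in S_c^m$ for $n\neq0$. By
nonstationary phase, for $n\ge1$ and $f\in S^m_c$,
\begin{equation}\label{hol}
(1-P)(fe^{in\phi})=O(t^{-\infty})\quad\text{in every }H^k .
\end{equation}
The same holds after applying $\p_t$ and $\alpha\p_\alpha$, which commute with
$P$.

\begin{lemma}\label{size}
Let $g\in S^0_c$ be bounded, and let $\|u-U[g]\|_{X^k}=O(t^{-2/3})$ for all
$k$. Then $(W_\alpha,R)$ is $O(1)$ in $H^k$ and $O(t^{-1/2})$ in
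$W^{k,\infty}$. Moreover, with an absolute constant $C$,
\[
\A\to0,\qquad \B\le\big(C\|g(t)\|_*+o(1)\big)t^{-1/2}.
\]
\end{lemma}
\begin{proof}
Up to $O(t^{-2/3})$ in $W^{k,\infty}$ we have
$(W_\alpha,R)=(\omega^2,\omega)Ae^{i\phi}$. The part of this function outside a
fixed compact set of nonzero frequencies is $O(t^{-\infty})$. Inside that set,
a Littlewood--Paley projection acts as multiplication by its symbol at
$-\omega^2$, with error $O(t^{-3/2+})$. Since
$\omega^{5/2}|A|=t^{-1/2}|g|$, the bound for $\B$ follows. The other bounds
follow from \eqref{U} and interpolation.
\end{proof}

Suppose that $s=t+c_1+O(t^{-3/4})$ and $\beta=\alpha+c_2+O(t^{-3/4})$ in the
cone, with the corresponding bounds for derivatives. A Taylor expansion of the
phase gives
\begin{equation}\label{shift}
U_\gamma(s,\beta)=U_{\gamma'}(t,\alpha)+O(t^{-3/4+})\ \text{ in }H^k,\qquad
\gamma'=\gamma e^{i(c_1\omega-c_2\omega^2)} .
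\end{equation}
The scaling \eqref{scaling} changes $\gamma(v)$ into $\gamma(\lambda v)$ times
a smooth factor of modulus one. So translations and scalings preserve the class
of outgoing solutions and the norm $\|\gamma\|_*$.

\subsection{Two propositions and the proof of the main theorem}

\begin{proposition}\label{waveop}
There is $\eta_*>0$ such that every $\gamma\in C_c^\infty((0,\infty))$ with
$\|\gamma\|_*\le\eta_*$ is the profile of an outgoing solution on some interval
$[T,\infty)$.
\end{proposition}

For a solution on $[0,\infty)$ put
\[
\mathcal K(u)=\sup_{t\ge0}\ \sup_{\Im z<0}\ |\Im z|\,
\Big|\frac{Z''(t,z)}{Z'(t,z)}\Big| .
\]

\begin{proposition}\label{gluing}
There are constants $c_0,C_0,\epsilon_0>0$ such that for every
$\epsilon\in(0,\epsilon_0]$ and $\vartheta\in\R$ there is a number
$\zeta_0\in[c_0\epsilon,C_0\epsilon]\,e^{i\vartheta}$ with the following
property. Let $u^1$ be an outgoing solution on $[0,\infty)$ with profile
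$\gamma^1$, where $\|\gamma^1\|_*\le\epsilon_0$, and let $\alpha_1\in\R$. Then
there are an outgoing solution $u$ on $[0,\infty)$, with a profile $\gamma$,
and a point $\alpha_*$ such that
\begin{gather}
|\log Z_\alpha(0,\alpha_*)-\log Z^1_\alpha(0,\alpha_1)-\zeta_0|\le\epsilon^2,
\label{g1}\\
\|\gamma\|_*^2+\mathcal N(u)\le
e^{C_0\epsilon}\big(\|\gamma^1\|_*^2+\mathcal N(u^1)\big)+C_0\epsilon^2,
\label{g2}\\
\mathcal K(u)\le\max\{\mathcal K(u^1),C_0\epsilon\}+\epsilon^2 .\label{g3}
\end{gather}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\vartheta=\arg\zeta$ and $\epsilon$ small. Let $n$ be the integer part of
$|\zeta|/|\zeta_0|$, so that $n\epsilon\le|\zeta|/c_0$. Starting from the zero
solution, apply Proposition \ref{gluing} $n$ times. By \eqref{g2}, at every
stage
\[
\|\gamma\|_*^2+\mathcal N(u)\le C_0n\epsilon^2e^{C_0n\epsilon}
\le C(\zeta)\epsilon .
\]
So the iteration is legitimate and (iv) holds. By \eqref{g1} and \eqref{g3},
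the error in (i) and $\mathcal K(u)$ are both at most
$C_0\epsilon+n\epsilon^2\le C(\zeta)\epsilon$.

We now use the univalence criterion of Ahlfors and Becker \cite{Ah,BP}: if
$\sup2|\Im z||Z''/Z'|<1$ in a half plane, then $Z$ extends to a quasiconformal
homeomorphism of the plane. This gives (ii). The decay in (iii) is Lemma
\ref{size}.
\end{proof}

\section{Energy estimate along pseudo-orbits}\label{energy}

A \emph{pseudo-orbit} on $[T,S]$ is a continuous, piecewise smooth path
$\sigma\mapsto(t_\sigma,u_\sigma)$, where $u_\sigma$ is a state and $t_\sigma$
is nondecreasing from $T$ to $S$. We only use paths parametrized by time,
joined by straight segments at fixed times. The \emph{defect} is
\[
d(t)=\int_{t\le t_\sigma\le2t}
\big|\p_\sigma u_\sigma-(\p_\sigma t_\sigma)\mathcal F(u_\sigma)\big|_{u_\sigma}
\,d\sigma .
\]

\begin{lemma}\label{shadow}
There is $\eta>0$ such that for every $K\ge1$ there are $T_K,C_K$ with the
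following property. Suppose that a pseudo-orbit on $[T,S]$, with $T\ge T_K$,
satisfies
\begin{equation}\label{hyp}
\A(u_\sigma)\le\eta,\quad \B(u_\sigma)\le\eta t_\sigma^{-1/2},\quad
\H_{99}(u_\sigma)\le K,\quad d(t)\le Kt^{-2/3}.
\end{equation}
Then the solution $u$ through its endpoint exists on $[T,S]$. For
$t=t_\sigma$,
\begin{equation}\label{sh}
\|(W_\alpha,R)(t)-(W_\alpha,R)_\sigma\|_{H^4}
\le C_K\sum_{n\ge0}2^{n/100}d(2^nt)^{19/20}\lesssim_K t^{-3/5}.
\end{equation}
\end{lemma}

\begin{proof}
Let $u^\sigma$ be the solution with $u^\sigma(t_\sigma)=u_\sigma$. Suppose that
for some $t_*\ge T$ all these solutions exist on $[t_*,t_\sigma]$ and satisfy
there
\begin{equation}\label{boot}
\A(u^\sigma(t))\le2\eta,\qquad \B(u^\sigma(t))\le2\eta t^{-1/2}.
\end{equation}
Fix $t\ge t_*$. The derivative $(w,q)=\p_\sigma u^\sigma$ solves the linearized
equation. At time $t_\sigma$ it equals
$\p_\sigma u_\sigma-(\p_\sigma t_\sigma)\mathcal F(u_\sigma)$. Let $\Sigma_n$
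be the set of parameters with $2^nt\le t_\sigma\le2^{n+1}t$. Theorem \ref{ait}
gives
\begin{equation}\label{grow}
\sup_{\Sigma_n}\H_{99}(u^\sigma(t))\lesssim K2^{C\eta^2n},\qquad
\int_{\Sigma_n}|(w,q)(t)|_{u^\sigma(t)}\,d\sigma
\lesssim2^{C\eta^2n}d(2^nt).
\end{equation}
With $r=q-Rw$ we have
\[
\p_\sigma W_\alpha=w_\alpha,\qquad \p_\sigma R=Y(r_\alpha+R_\alpha w).
\]
Also $\|Y\|_{W^{1,\infty}}+\|R_\alpha\|_{L^4}\lesssim1+\H_{99}$ and
$\|w\|_{L^4}\lesssim\|w\|_{\dot H^{1/4}}$. Therefore
\[
\|\p_\sigma(W_\alpha,R)\|_{H^{-1}}\lesssim(1+\H_{99})^2\,|(w,q)|_{u^\sigma}.
\]
Let $\Delta$ be the difference of the values of $(W_\alpha,R)(t)$ for two
parameters in $\Sigma_n$. Then
$\|\Delta\|_{H^{-1}}\lesssim_K2^{C\eta^2n}d(2^nt)$. We interpolate this with
the bound for $\H_N$, where $N=20k+19$. Writing
$K_N=\sup_\sigma\H_N(u_\sigma)$, we get
\begin{equation}\label{interp}
\|\Delta\|_{H^k}\lesssim_{K,N}2^{C_N'\eta^2n}
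\big(d(2^nt)+K_N^{1/20}d(2^nt)^{19/20}\big).
\end{equation}
This holds for every $k\ge4$, provided that $\A\le\eta_N$ for the solutions
involved.

Take $k=4$, so $N=99$. Choose $\eta$ with $2\eta\le\eta_{99}$ and
$C'_{99}\eta^2\le1/100$. If $t_\sigma=t$, then $u^\sigma(t)=u_\sigma$. Summing
over $n$ therefore bounds the distance from such a $u_\sigma$ to
$u^{\sigma'}(t)$, for all $\sigma'\ge\sigma$, by the right side of \eqref{sh}.
For $t\ge T_K$ this is much smaller than $\eta t^{-1/2}$. So \eqref{boot} holds
with $3\eta/2$ in place of $2\eta$, and the norms in Theorem \ref{lwp} stay
bounded. The set of parameters is compact, so a continuity argument allows us
to take $t_*=T$.
\end{proof}

\section{Approximate solutions and the wave operator}\label{wkb}

\subsection{The ansatz}
In this section we expand $\E_2$ in its Taylor series. Modulo a given class
$O^m$ only finitely many terms matter. The Taylor remainder decays in $H^k$ as
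fast as we wish if we expand far enough. The nonlinear terms of $\E$ involve
only $W_t$, $W_\alpha$ and $Q_\alpha$.

For $n\ge1$, the linear part of $\E$ sends $i(w_n,q_n)e^{in\phi}$ to
$\Re[(E_1,E_2)e^{in\phi}]$, where
\begin{equation}\label{lin}
E_1=in\omega(w_n-\omega q_n)+\p_tw_n+\p_\alpha q_n,\qquad
E_2=w_n-n\omega q_n+i\p_tq_n .
\end{equation}
For $n\ge2$ the algebraic part of \eqref{lin} is invertible. So an error of
order $m$ in the $n$-th harmonic is removed, modulo order $m+1$, by a
correction of order $m$. For $n=1$, a correction of $w_1$ replaces an error
$(E_1,E_2)$ by $(E_1-i\omega E_2,0)$.

For later use we allow a perturbation $\mathcal P(u)$. It is a pair of real
power series without constant term in $W,Q,\p W,\p Q$ and their conjugates,
whose coefficients obey $|\p^\kappa(\cdot)|\le C_\kappa t^{-1-|\kappa|}$ in the
cone. Suppose that its linear part, applied to $iAe^{i\phi}(1,\omega^{-1})$
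with the amplitudes frozen, is $\Re[(m_1,m_2)Ae^{i\phi}]$. We put
\begin{equation}\label{T}
p=-\tfrac12(m_1-i\omega m_2),\qquad
\mathcal T(g)=(\p_t+v\p_\alpha)g-\frac i{2t}|g|^2g-pg .
\end{equation}

\begin{lemma}\label{ansatz}
For $g\in S^0_c$ there is a pair
\[
\U(g)=U[g]+(W_0,0)+u',\qquad W_0=-iP(\omega^2|A|^2)\in S^1,
\]
where $u'\in O^{3/2}$ has only positive harmonics and is supported in the
support of $g$, such that in the cone (everywhere if $\mathcal P=0$)
\begin{equation}\label{res}
(\E+\mathcal P)(\U(g))=
\big(\Re[2t^{-1/2}\omega^{-5/2}\mathcal T(g)e^{i\phi}],0\big)
+\mathcal R_0+\mathcal R_1 .
\end{equation}
Here $\mathcal R_0\in S^2$ and $\mathcal R_1\in O^{5/2}$. The functions
$u',\mathcal R_0,\mathcal R_1$ are sums of multilinear expressions in $g$ and
$\bar g$, and $\|\U(g)-U[g]\|_{X^k}=O(t^{-3/4+})$.
\end{lemma}

\begin{proof}
Give weight $1/2$ to $A$. Give weight $1$ to each derivative that does not fall
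on an exponential, and to each coefficient of $\mathcal P$. A term of weight
$m$ lies in $O^m$, and it contains only harmonics $n\equiv2m\pmod2$.

First ignore $\mathcal P$ and the derivatives of the amplitudes. Then
$U[g]+(W_0,0)$ satisfies $Q_\alpha=-W_t=W_\alpha/\omega$ and
$Q_t=-W_\alpha/\omega^2$. Hence
\[
\E_1=0,\qquad \E_2=\Im W+\frac{|Y|^2-1}{2\omega^2}.
\]
Up to weight one,
$Y=1-\omega^2Ae^{i\phi}-\omega^4A^2e^{2i\phi}$, and
$\Im W_0=-\frac12\omega^2|A|^2$. So the terms of weight $1/2$ and $1$ cancel.
At weight $3/2$ the first harmonic of $\E_2$ is
$\Re[\omega^4|A|^2Ae^{i\phi}]$.

Now restore the ignored terms. By \eqref{lin}, the first harmonic of weight
$3/2$ has
\begin{align*}
E_1-i\omega E_2&=\p_tA+\p_\alpha(A/\omega)+\omega\p_t(A/\omega)
-i\omega^5|A|^2A-2pA\\
&=2t^{-1/2}\omega^{-5/2}\mathcal T(g).
\end{align*}
We correct $w_1$ as above and remove the third harmonic. At weight $2$ only the
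harmonics $0,2,4$ occur, and we remove the last two. This gives \eqref{res}.
Finally, $\|W_0\|_{\dot H^{1/4}}=O(t^{-3/4+})$, and $u'=O(t^{-1+})$ in $H^k$.
\end{proof}

\subsection{Expansion to all orders}

\begin{lemma}\label{allorders}
For $\gamma\in C_c^\infty((0,\infty))$ there is a path of states $u_{app}$,
defined for large $t$ and of bounded energy, such that
\[
d(t)=O(t^{-\infty}),\qquad \|u_{app}-U_\gamma\|_{X^k}=O(t^{-3/4+}).
\]
The functions $\p^\kappa(W_t,W_\alpha,Q_\alpha)$ are $O(t^{-1/2})$ everywhere,
and they are $O(t^{-2-|\kappa|+})$ where $v\notin\operatorname{supp}\gamma$.
For $\gamma=\epsilon\gamma_0$ with $\gamma_0$ fixed and $\epsilon\le1$, all the
constants are $O(\epsilon)$.
\end{lemma}

\begin{proof}
Take $\mathcal P=0$ and $g_0=\gamma e^{\frac i2|\gamma|^2\log t}$, so that
$\mathcal T(g_0)=0$. For $m=2,\frac52,3,\dots$ we construct $u=\U(g)+u''$ with
\[
\E(u)\in O^m,\qquad g-g_0\in S^1_c,\qquad
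W''_t,\ W''_\alpha,\ Q''_\alpha\in O^2 .
\]
For $m=2$ take $\U(g_0)$. Its error of order $2$ lies in the zero harmonic. The
passage from $m$ to $m+\frac12$ has three steps.

\emph{The zero harmonic.} We must solve $\Im(W_t+Q_\alpha)=f_1$ and
$\Re(Q_t-iW)=f_2$, with real $f_1,f_2\in S^m$. The correction $W=2iPf_2$ takes
care of $f_2$, modulo $S^{m+1}$. For $f_1$ we solve
\[
W_t+Q_\alpha=2iPf_1,\qquad Q_t=iW
\]
by Duhamel's formula from $t=\infty$. The homogeneous flow is unitary on
$L^2\times\dot H^{1/2}$, and time derivatives commute with the formula. So
\[
\|\p_t^j(W,Q)\|_{L^2\times\dot H^{1/2}}=O(t^{3/2-m-j+}).
\]
We have $Q_\alpha=2iPf_1-W_t$ and $W_\alpha=-i\p_tQ_\alpha$. Induction on the
number of $\alpha$-derivatives then gives $W_t,Q_\alpha\in S^m$ and
$W_\alpha\in S^{m+1}$. By interpolation, $\|(W,Q)\|_{X^k}=O(t^{1-m+})$.

\emph{The other nonresonant terms.} These are removed with \eqref{lin}. The
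corrections made so far change the nonlinear terms by $O^{m+1/2}$. What is left
at order $m$ is $(\Re[fe^{i\phi}],0)$ with $f\in S^m_c$, and $f=0$ if $m=2$.

\emph{The resonant term.} For $m\ge5/2$ replace $g$ by
$g+e^{\frac i2|\gamma|^2\log t}\chi$. The linearization of $\mathcal T$ at
$g_0$ cancels $f$ if, along the rays $v=\mathrm{const}$,
\[
t\,\frac{d\chi}{dt}=L\chi+\tilde f,\qquad L\chi=i\gamma\Re(\bar\gamma\chi).
\]
Here $\tilde f\in S_c^{m-3/2}$ is a multiple of $t^{3/2}f$. Since $L^2=0$, a
solution is
\[
\chi(t)=-\int_t^\infty\Big(1+L\log\frac t{t'}\Big)\tilde f(t')\,\frac{dt'}{t'}
\in S_c^{m-3/2}.
\]
In any multilinear expression, replacing a factor $g$ by $\chi$ raises the
order by $m-3/2$. Hence $\mathcal R_0$, $\mathcal R_1$, the cross terms with
$u''$ and the remaining terms of $\mathcal T$ all change by $O^{m+1/2}$. This
completes the induction.

The corrections made at stage $m$ are $O(t^{2-m+})$ in $L^2\times\dot H^{1/2}$,
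with all derivatives, and they are all $O(t^{-1+})$ in $X^k$. We apply $P$ to
the oscillating terms, which is harmless by \eqref{hol}. Then we sum the
corrections by Borel's procedure, with cutoffs in time. The bound for $d$
follows from \eqref{defect2}. Where $v\notin\operatorname{supp}\gamma$, only
the zero harmonic survives modulo $O(t^{-\infty})$, and there
$W_t,W_\alpha,Q_\alpha$ have order $2$.

If $\gamma=\epsilon\gamma_0$, every correction is obtained by a uniformly
bounded linear operation from an error of size $O(\epsilon)$. The cutoffs can
therefore be chosen independently of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{waveop}]
If $\eta_*$ is small, Lemma \ref{size} shows that $u_{app}$ satisfies
\eqref{hyp} on some interval $[T,\infty)$. Let $u^S$ be the solution on $[T,S]$
with $u^S(S)=u_{app}(S)$. By \eqref{sh}, $\A(u^S(t))\to0$ as $t\to\infty$,
uniformly in $S\ge t$. So for each $k$, \eqref{interp} applies for large $t$.
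Since $d=O(t^{-\infty})$, the functions $(W_\alpha,R)$ converge in $H^k$ as
$S\to\infty$. The limit differs from that of $u_{app}$ by $O(t^{-\infty})$.

For the low frequencies we use $\p_\sigma(W,Q)=(w,r+Rw)$, the bound
\eqref{grow}, and
$\|Rw\|_{L^2}\lesssim\|R\|_{L^4}\|w\|_{\dot H^{1/4}}$. They show that $u^S$
converges in $X^k$ to a limit $u$, and that
\begin{equation}\label{close}
\|u-u_{app}\|_{X^k}=O(t^{-\infty})\quad\text{for all }k .
\end{equation}
The energies of the $u^S$ are bounded, so $u$ has finite energy. It solves
\eqref{ww}, and by \eqref{sh} and Theorem \ref{lwp} it is smooth on all of
$[T,\infty)$.
\end{proof}

For $\gamma=\epsilon\gamma_0$ with $\epsilon$ small, the time $T$ does not
depend on $\epsilon$. Moreover $d$ and $K_N$ in \eqref{interp} are
$O(\epsilon)$. So each of the bounds \eqref{close} holds on $[T,\infty)$ with a
constant that is $O(\epsilon)$ as $\epsilon\to0$.

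\subsection{The long wave}
Below, $c$ and $C$ denote absolute constants.

\begin{lemma}\label{long}
For small $\epsilon>0$ and any $\vartheta\in\R$ there are an outgoing solution
$u^0$ on $[0,\infty)$, with profile $\gamma^0$, and a trajectory
$\dot\alpha_0=b^0(t,\alpha_0)$ such that the following holds. Put
$f=(W^0_\alpha,R^0,b^0,a^0-1)$.
\begin{enumerate}
\item[(a)] $\zeta_0:=\log Z^0_\alpha(0,\alpha_0(0))\in
[c\epsilon,C\epsilon]\,e^{i\vartheta}$.
\item[(b)] $\|\gamma^0\|_*+\mathcal N(u^0)^{1/2}+\A\le C\epsilon$ and
$\B\le C\epsilon(1+t)^{-1/2}$.
\item[(c)] $\|(W^0_\alpha,R^0)\|_{H^k}\le C_k$ and
$\|\p^\kappa f\|_{L^\infty}\le C_\kappa(1+t)^{-1/2}$.
\item[(d)] $|\p^\kappa f|\le C_\kappa(1+t)^{-7/4-|\kappa|}$ if
$|\alpha-\alpha_0(t)|\le t/2$. For $|\kappa|\le1$ we have
$C_\kappa\le C\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\gamma_0\in C_c^\infty((1,2))$ equal to $1$ on $[\frac54,\frac74]$, and
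take the solution just constructed with profile $\epsilon\gamma_0$. The time
derivatives of $(W_t,W_\alpha,R)$ are bounded, by the equations. Interpolating
in time with \eqref{close}, we see that the pointwise bounds of Lemma
\ref{allorders} hold for the solution itself. They pass to $b$ and $a$ through
the local formulas
\[
b=(\bar R-W_t)Y,\qquad a=(1+iD_tR)Z_\alpha .
\]
At a large fixed time $T_0$, and for $v\in[\frac54,\frac74]$,
\[
\log Z_\alpha=\epsilon(\omega T_0)^{-1/2}
\big(e^{i\phi+\frac i2\epsilon^2\log T_0}+O(T_0^{-1/5})\big).
\]
The modulus of this function is comparable to $\epsilon$, and its argument
takes every value. We start the trajectory at a point where the argument is
$\vartheta$. Since $b=O(\epsilon t^{-1/2})$, we have $\alpha_0(t)=O(t^{1/2})$.
So after a fixed time the region $|\alpha-\alpha_0|\le t/2$ lies outside the
cone $1\le v\le2$. This gives (d). Finally we translate time by $T_0$.
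\end{proof}

\section{Inserting a short wave into a long one}\label{glue}

We prove Proposition \ref{gluing}, with $\zeta_0$ from Lemma \ref{long}.
Implicit constants may depend on $u^1$ and $\epsilon$. They do not depend on
the small parameter $\lambda$ unless we write $O_\lambda$. All the statements
in the proposition are scale invariant, so we work in the units of $u^1$. We
replace $u^0$ and $\alpha_0$ by their images under \eqref{scaling}, and keep
the same names. The long wave now has wavelength of order $\lambda^{-2}$.

\subsection{The equations in the frame of a particle}
Put $x=\alpha-\alpha_0(t)$, $j=|Z^0_\alpha|^2$ and $D=\p_t+b^0\p_\alpha$. A
subscript $c$ denotes the value at $x=0$. In the variables $(t,x)$ we have
$D=\p_t+\mathsf m\,x\p_x$, where $\mathsf m=(b^0-b^0_c)/x$. By Lemma
\ref{long}(c), the functions $Z^0_\alpha,Y^0,a^0$ are bounded in
$W^{k,\infty}$, and
\begin{equation}\label{global}
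\|(Z^0_{\alpha\alpha},DZ^0_\alpha,R^0_\alpha,b^0_\alpha,\mathsf m)\|_{W^{k,\infty}}
\lesssim\lambda(1+\lambda t)^{-1/2}\le t^{-1/2}.
\end{equation}
Define functions $\ell,s,\mu$ of time by
\[
\frac{\dot\ell}\ell=(b^0_\alpha)_c,\quad\ell(\infty)=1,\qquad
\dot s=\Big(\frac{a^0_c}{j_c\ell}\Big)^{1/2},\quad s(0)=0,\qquad
\mu=j_c\ell^2\dot s,
\]
and let $\beta=x/\ell$. By Lemma \ref{long}(d), each of
$j_c,a^0_c,\ell,\dot s,\mu$ differs from $1$ by at most
$C\epsilon(1+\lambda t)^{-7/4}$.

For a holomorphic pair $\tilde u=(\tilde W,\tilde Q)(s,\beta)$ we define
\begin{equation}\label{plus}
\begin{gathered}
u^0\oplus\tilde u=(W^0+w,\ Q^0+R^0w+r),\\
w=Z^0_\alpha\xi,\qquad \xi=\ell\tilde W,\qquad r=\mu\tilde Q .
\end{gathered}
\end{equation}
Its complex velocity is $R^0+\rho$, where
$\rho=(r_\alpha+R^0_\alpha w)/Z_\alpha$. We substitute \eqref{plus} in
\eqref{E}, and use $\E(u^0)=0$, $DZ^0=\bar R^0$ and $DR^0=i-ia^0Y^0$. The terms
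with an undifferentiated $R^0$ cancel. We obtain the exact formulas
\begin{equation}\label{exact}
\begin{aligned}
\E_1&=\Im\big[(D+b^0_\alpha)(j\xi)+r_\alpha+\bar w_\alpha Dw\big],\\
\E_2&=\Re\big[Dr-ia^0\xi-\rho Dw\big]+\tfrac12|\rho|^2 .
\end{aligned}
\end{equation}
In the variables $(s,\beta)$ we have $\p_\alpha=\ell^{-1}\p_\beta$ and
\[
D=\dot s(\p_s+e\p_\beta),\qquad
e=\frac{b^0-b^0_c-x(b^0_\alpha)_c}{\ell\dot s}.
\]
Since $\mu/\ell=j_c\ell\dot s$ and $\mu\dot s=a^0_c\ell$, the formulas
\eqref{exact} become
\begin{equation}\label{norm}
\E(u^0\oplus\tilde u)=\operatorname{diag}(j_c\ell\dot s,\ a^0_c\ell)\,
(\E+\mathcal P)(\tilde u).
\end{equation}
Every term of $\mathcal P$ contains at least one of the factors
\begin{equation}\label{factors}
j/j_c-1,\quad a^0/a^0_c-1,\quad e,\quad Z^0_{\alpha\alpha},\quad DZ^0_\alpha,
\quad R^0_\alpha,\quad b^0_\alpha,\quad\dot\ell,\quad\dot\mu .
\end{equation}
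The linear part of $\E+\mathcal P$ is
\begin{equation}\label{linP}
\begin{gathered}
\Im\Big[\frac j{j_c}(\tilde W_s+e\tilde W_\beta)+\tilde Q_\beta
+p_1\tilde W\Big],\qquad
\Re\Big[\tilde Q_s+e\tilde Q_\beta-i\frac{a^0}{a^0_c}\tilde W
+p_2\tilde Q\Big],\\
p_1=\frac{(D+b^0_\alpha)(j\ell)}{j_c\ell\dot s},\qquad p_2=\p_s\log\mu .
\end{gathered}
\end{equation}

Fix a cone whose interior contains the support of $\gamma^1$. For small
$\lambda$, Lemma \ref{long}(d) applies between $\beta=0$ and this cone. It
shows that the factors \eqref{factors} obey
\begin{equation}\label{varpi}
|\p^\kappa(\cdot)|\lesssim\varpi(s)s^{-|\kappa|},\qquad
\varpi(s)=\lambda(1+\lambda s)^{-7/4}.
\end{equation}
For example, $|j/j_c-1|\lesssim\lambda^2s(1+\lambda s)^{-11/4}$ and
$|e|\lesssim\lambda^3s^2(1+\lambda s)^{-15/4}$. Since $\varpi\le1/s$, Lemma
\ref{ansatz} applies in the variables $(s,\beta)$, uniformly in $\lambda$. In
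addition $\int_0^\infty\varpi\,ds=4/3$.

\subsection{The short wave for large times}
Let $g$ solve $\mathcal T(g)=0$ with $g=\gamma^1$ at $s=1$. Along the rays,
\begin{equation}\label{g}
g=\gamma^1\exp\Big(\int_1^sp\,ds'+\frac i2\int_1^s|g|^2\,\frac{ds'}{s'}\Big).
\end{equation}
By \eqref{varpi}, $g$ is bounded in $S^0_c$, uniformly in $\lambda$. As
$\lambda\to0$ it converges to $\gamma^1e^{\frac i2|\gamma^1|^2\log s}$, with all
derivatives, for bounded $s$.

In \eqref{linP} the coefficients $e$, $j/j_c-1$ and $a^0/a^0_c-1$ contribute
only to $\Im p$. Hence
\[
\Re p=-\tfrac12(p_1+p_2)=-\tfrac12\p_s\log(j_c\ell^2\mu)+O(\lambda\varpi).
\]
It follows that, for small $\lambda$ and with an absolute constant $C$,
\begin{equation}\label{amp}
|g|\le e^{C\epsilon}|\gamma^1| .
\end{equation}

Let $\tilde u_\lambda$ be $\U(g)$, with $P$ applied to the oscillating terms,
and let $u_\lambda=u^0\oplus\tilde u_\lambda$.

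\begin{lemma}\label{outer}
Suppose that $\epsilon+\|\gamma^1\|_*$ is below an absolute constant. Then, for
$t$ larger than a time independent of $\lambda$,
\begin{equation}\label{outerb}
\begin{gathered}
\A(u_\lambda)\le\frac\eta2,\qquad \B(u_\lambda)\le\frac\eta2t^{-1/2},\qquad
\H_{99}(u_\lambda)\lesssim1,\\
|\p_tu_\lambda-\mathcal F(u_\lambda)|_{u_\lambda}\lesssim t^{-5/3}.
\end{gathered}
\end{equation}
Moreover $\|u_\lambda-U_\gamma\|_{X^k}=O_\lambda(t^{-3/4+})$ for a profile
$\gamma$ with
\begin{equation}\label{newgamma}
\|\gamma\|_*^2\le C\epsilon^2+e^{C\epsilon}\|\gamma^1\|_*^2 .
\end{equation}
\end{lemma}

\begin{proof}
The long wave contributes at most $C\epsilon$ to $\A$, at most
$C\epsilon t^{-1/2}$ to $\B$, and $O(1)$ to $\H_{99}$. By \eqref{global} and
\eqref{varpi},
\begin{equation}\label{frozen}
(w_\alpha,\rho)=\big((Z^0_\alpha)_c\,\tilde W_\beta,\ \mu\ell^{-1}Y^0_c\,
\tilde R\big)+O(t^{-1+})\quad\text{in }W^{k,\infty},
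\end{equation}
and $(w_\alpha,\rho)$ is bounded in $H^k$. So the first three bounds in
\eqref{outerb} follow from Lemma \ref{size} and \eqref{amp}.

We estimate the defect by \eqref{defect2}. The errors caused by the projection
are $O(t^{-\infty})$, by \eqref{hol} and the form $D=\p_t+\mathsf m\,x\p_x$. We
split the rest with a cutoff in $\beta/s$ that is supported in the cone and
equals one near the support of $g$.

In the cone we use \eqref{norm} and \eqref{res}. The term $\mathcal R_0\in S^2$
is $O(t^{-7/4+})$ in $\dot H^{1/4}\cap\dot H^{3/4}$, and $\mathcal R_1$ is
$O(t^{-2+})$ in $H^1$.

Off the support of $g$ we have $r=0$, and $\xi=\ell W_0$ is real. So the linear
terms in \eqref{exact} vanish there. Both $W_0$ and $\beta\p_\beta W_0$ belong
to $S^1$. By \eqref{global}, each of $w_\alpha,Dw,\rho$ is then
$O(t^{-3/2+})$ in $W^{1,\infty}$ and $O(t^{-1+})$ in $H^1$ in that region. The
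nonlinear terms are therefore $O(t^{-5/2+})$ in $H^1$. This proves
\eqref{outerb}.

Now fix $\lambda$ and let $t\to\infty$. By \eqref{varpi} and \eqref{g},
\[
g=\gamma^\flat e^{\frac i2|\gamma^\flat|^2\log s}+O_\lambda(s^{-3/4+}),
\]
with derivatives, where $\gamma^\flat\in C_c^\infty$ and
$|\gamma^\flat|\le e^{C\epsilon}|\gamma^1|$. In the cone, Lemma \ref{long}(d)
gives $s=t+c_1+O_\lambda(t^{-3/4})$ and $\beta=\alpha+c_2+O_\lambda(t^{-3/4})$.
It also shows that $Z^0_\alpha-1$, $R^0$, $\ell-1$ and $\mu-1$ are
$O_\lambda(t^{-7/4})$ there. By Lemma \ref{ansatz}, \eqref{mult} and
\eqref{shift}, $u_\lambda-u^0$ is thus within $O_\lambda(t^{-3/4+})$ in $X^k$
of $U_{\gamma^\sharp}$, for a profile with $|\gamma^\sharp|=|\gamma^\flat|$.
The profile $\gamma^0$ of the rescaled long wave is supported where
$v\ge1/\lambda$. The two supports are disjoint, so
$U_{\gamma^0}+U_{\gamma^\sharp}=U_\gamma$ with
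$\gamma=\gamma^0+\gamma^\sharp$. This profile satisfies \eqref{newgamma}.
\end{proof}

\subsection{The short wave for bounded times}
Let $s_0$ be large. The solution $u^1$ need not be well localized, so we
approximate it on $[0,s_0]$. First cut it off to a compact set of negative
frequencies. Then multiply it by a slowly varying Schwartz function, equal to
one at the origin, whose Fourier transform has compact support. This gives a
holomorphic path $u^2$ with values in the Schwartz class. We can make $u^2-u^1$
as small as we wish in $X^{101}$, and $\E(u^2)$ as small as we wish in $H^5$.

For bounded $s$, the factors \eqref{factors} and their $\beta$-derivatives are
$O(\lambda(1+|\beta|)^2)$. So \eqref{norm} gives, on $[0,s_0]$,
\begin{equation}\label{inner}
\|\E(u^0\oplus u^2)\|_{H^5}\lesssim\|\E(u^2)\|_{H^5}+o(1)\qquad(\lambda\to0).
\end{equation}
In the same way, \eqref{frozen} holds for $u^0\oplus u^2$ with an error $o(1)$
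in $H^k$.

\subsection{Proof of Proposition \ref{gluing}}
We choose the parameters in the order $t_1$, $s_0$, $u^2$, $\lambda$, $S$. If
$\epsilon_0$ is small, the profile $\gamma$ of Lemma \ref{outer} satisfies
$\|\gamma\|_*\le\eta_*$. Let $u$ be the outgoing solution with this profile
given by Proposition \ref{waveop}. We show that $u$ extends back to $t=0$ and
has the required properties.

\emph{Step 1: the pseudo-orbit.} On $[t_1,S]$ we follow $u^0\oplus u^2$ until
$s=s_0$. We then pass to $u_\lambda$ along a straight segment, and follow
$u_\lambda$ until $t=S$. Finally we pass to $u(S)$ along a straight segment.

On the first piece, the bounds for $\A,\B,\H_{99}$ in \eqref{hyp} follow from
Lemma \ref{size} applied to $u^1$, exactly as in Lemma \ref{outer}. By
\eqref{inner}, the defect of this piece is as small as we wish.

At $s=s_0$, both $u^1$ and $\tilde u_\lambda$ are within $O(s_0^{-3/4+})$ of
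$U_{\gamma^1}$ in $X^{101}$, once $\lambda$ is small. So the bounds persist
along the first segment. If $\Delta w,\Delta r$ denote the increments of $w,r$
along it, its defect is at most the supremum of
\[
\|\Delta w\|_{\dot H^{1/4}}+\|\Delta r-\rho\,\Delta w\|_{\dot H^{3/4}}
\lesssim s_0^{-2/3}.
\]
Here we used \eqref{mult} and the boundedness of $\rho$ in $H^1$. The large
velocity $R^0$ does not enter.

The third piece is covered by Lemma \ref{outer}. The last segment has length
$O_\lambda(S^{-3/4+})$ in $X^{101}$. For large $S$ the bounds persist along it,
and its defect is at most $S^{-2/3}$.

Thus \eqref{hyp} holds for all large $t_1$, with a constant $K$ that does not
depend on $t_1,s_0,u^2,\lambda,S$. We fix $t_1\ge T_K$. By Lemma \ref{shadow},
$u$ extends to $[t_1,\infty)$. Increasing $t_1$ and $S$ if necessary, we also
have
\begin{equation}\label{late}
\|W_\alpha(t)\|_{L^\infty}\le C\epsilon\qquad(t\ge t_1).
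\end{equation}

\emph{Step 2: the interval $[0,t_1]$.} Consider the sum in \eqref{sh} at
$t=t_1$. The terms with $2^{n+1}t_1\ge s_0/2$ contribute $O(s_0^{-3/5})$. The
finitely many other terms can be made arbitrarily small by the choice of $u^2$
and $\lambda$. So at time $t_1$, $u$ is as close as we wish to $u^0\oplus u^2$
in the norm of \eqref{sh}.

On $[0,t_1]$ the path $u^0\oplus u^2$ satisfies the hypotheses of Lemma
\ref{short} below, with a constant that depends only on $u^1$ and $t_1$. Indeed
$\|(Y^0_\alpha,R^0_\alpha)\|_{H^5}$ is bounded uniformly in $\lambda$. Using
\eqref{inner}, we conclude that $u$ extends to $[0,\infty)$. Moreover, for any
prescribed $\delta_1>0$ we can arrange that on $[0,t_1]$
\begin{equation}\label{final}
\begin{aligned}
\|\log Z_\alpha-\log Z^0_\alpha-\log Z^1_\alpha(s,\beta)\|_{H^1}&\le\delta_1,\\
\|R-R^0-\mu\ell^{-1}Y^0_c\,R^1(s,\beta)\|_{H^1}&\le\delta_1 .
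\end{aligned}
\end{equation}

\emph{Step 3: the three estimates.} Take
$\alpha_*=\alpha_0(0)+\ell(0)\alpha_1$. As $\lambda\to0$ we have
$\log Z^0_\alpha(0,\alpha_*)\to\zeta_0$. So \eqref{final} gives \eqref{g1}.

At $t=0$ and as functions of $x$, the pair $(\log Z^0_\alpha,R^0_\alpha)$ has a
norm in $\dot H^{1/2}\times L^2$ that does not depend on $\lambda$. It tends
weakly to zero as $\lambda\to0$. Hence \eqref{final} gives
\[
\mathcal N(u)\le\mathcal N(u^0)+e^{C\epsilon}\mathcal N(u^1)+\epsilon^2 .
\]
Together with \eqref{newgamma} and Lemma \ref{long}(b), this is \eqref{g2}.

For \eqref{g3} put $y=|\Im z|$. A bounded holomorphic function satisfies
$y|f'|\le\|f\|_{L^\infty}$. By \eqref{late}, this settles the times $t\ge t_1$.
It also bounds the contribution of the error in \eqref{final} by $C\delta_1$.
For $t\le t_1$ the two main terms in \eqref{final} contribute at most
\[
\min\{C\epsilon,\ O(\lambda^2y)\}+\min\{\mathcal K(u^1),\ O(y^{-1/2})\},
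\]
where the last bound holds because $\log Z^1_\alpha\in L^2$. We treat
$y\le1/\lambda$ and $y\ge1/\lambda$ separately, and find that this sum is at
most $\max\{\mathcal K(u^1),C\epsilon\}+o(1)$. This proves \eqref{g3} and the
proposition. \qed

\appendix
\section{Stability on a bounded time interval}\label{app}

The point of the following lemma is that its constants do not involve the
$L^2$ norms of $Y-1$ and $R$, which are large for the long wave.

\begin{lemma}\label{short}
Let $\hat u$ be a smooth path of states on $[0,T]$ with
\[
K^{-1}\le|\hat Y|\le K,\qquad\|(\hat Y_\alpha,\hat R_\alpha)\|_{H^5}\le K,
\qquad\|\E(\hat u)\|_{H^5}\le\delta .
\]
Let $u$ be a solution with
$\|(W_\alpha-\hat W_\alpha,R-\hat R)(T)\|_{H^4}\le\delta$. If
$\delta\le\delta(K,T)$, then $u$ extends to $[0,T]$, and
$\|(Y-\hat Y,R-\hat R)\|_{H^3}\le C(K,T)\delta$ there.
\end{lemma}

\begin{proof}
Put $y=Y-\hat Y$, $\rho=R-\hat R$ and $n=\|y\|_{H^3}+\|\rho\|_{H^{7/2}}$. We
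work where $n$ is small, and constants depend on $K$. By \eqref{defect},
$(\hat Y,\hat R)$ solves \eqref{diff} up to the errors
$-\hat Y^2\mathsf w_\alpha$ and
$\hat Y\big((\mathsf q-\hat R\mathsf w)_\alpha+\hat R_\alpha\mathsf w\big)$.
These are $O(\delta)$ in $H^4$.

Let $f,g$ be holomorphic. In $P(f\bar g)$ the frequency of $f$ dominates both
that of $g$ and that of the output. Young's inequality therefore gives, for
$\sigma\ge0$,
\begin{equation}\label{bil}
\|P(f\bar g_\alpha)\|_{H^\sigma}\lesssim
\min\big\{\|f\|_{H^\sigma}\|g_\alpha\|_{H^1},\
\|f_\alpha\|_{H^{\sigma+1}}\|g\|_{L^2}\big\}.
\end{equation}
For $g\in L^2$ we have $P(f\bar g)=[P,f]\bar g$. Hardy's inequality for the
kernel of the commutator gives
\begin{equation}\label{hardy}
\|P(f\bar g)\|_{L^\infty}\lesssim\|f_\alpha\|_{L^2}\|g\|_{L^2}.
\end{equation}
We write $Y=\hat Y+y$ and $R=\hat R+\rho$, and apply \eqref{bil} and
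\eqref{hardy}. The functions $b_\alpha,M,a$ are bounded, and
$b_{\alpha\alpha}$, $M_\alpha$, $a_\alpha$ are bounded in $H^{3/2}$, $H^2$,
$H^{5/2}$ respectively. Moreover
\[
\|b-\hat b\|_{L^\infty}+\|(b-\hat b)_\alpha\|_{H^{5/2}}+\|M-\hat M\|_{H^3}
+\|a-\hat a\|_{H^{7/2}}\lesssim n .
\]
Subtracting the two systems, we get
\[
D_ty=|Y|^2\rho_\alpha+f_1,\qquad D_t\rho=-iay+f_2,\qquad
\|f_1\|_{H^3}+\|f_2\|_{H^{7/2}}\lesssim n+\delta .
\]
The pair $(y_3,\rho_3)=\p_\alpha^3(y,\rho)$ solves the same system, with
sources of size $O(n+\delta)$ in $L^2\times H^{1/2}$.

The function $D_tY$ is bounded, by \eqref{diff}. Let $\Delta$ denote the
difference of the values at $\alpha$ and $\alpha'$. Differentiating \eqref{a},
\[
D_ta=\frac1{2\pi}\int\frac{2\Re(\overline{\Delta R}\,\Delta D_tR)
+|\Delta R|^2\big(b_\alpha(\alpha')-2\Delta b/\Delta\alpha\big)}
{(\Delta\alpha)^2}\,d\alpha' .
\]
This is bounded by Hardy's inequality, since $R_\alpha$ and
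$\p_\alpha D_tR=-i(aY)_\alpha$ are bounded in $L^2$. Now let
\[
E=\|(y,\rho)\|_{L^2}^2+\int\frac a{|Y|^2}|y_3|^2\,d\alpha
+\Re\int i\,\p_\alpha\rho_3\,\bar\rho_3\,d\alpha .
\]
Since $\rho$ is holomorphic, $E\approx n^2$. The transport term does not
contribute to the derivative of the last integral, because $b$ is real. The
leading terms in the derivatives of the two integrals are
$\pm2\Re\int a\,\bar y_3\,\p_\alpha\rho_3$, and they cancel. Hence
$|\dot E|\lesssim E+\delta^2$. Gronwall's inequality and Theorem \ref{lwp}
finish the proof.
\end{proof}

\end{document}
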